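\documentclass[12pt]{amsart}
\usepackage{amssymb, amsthm, amsfonts, amsmath}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\numberwithin{equation}{section}

\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\Qab{\Q^{\rm ab}}
\def\spt{\operatorname{spt}}
\def\vol{\operatorname{vol}}

\begin{document}

\title[Absolutely continuous spectrum]{Absolutely continuous spectrum in substitution tiling spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a substitution tiling system in $\R^n$ with hyperbolic expansion, in particular one of Pisot family type, has purely singular spectrum unless the determinant of the expansion lies in a cyclotomic field. An analogous theorem holds for substitution subshifts. We also construct substitutions with a Lebesgue component whose expansion factors generate any given real quadratic field.
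\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A diffraction pattern can have three parts: Bragg peaks, a singular continuous part, and an absolutely continuous, or diffuse, part. For a material modeled by a substitution tiling, one would like to read from the substitution which of these occur. Diffraction is governed by the spectral measures of the translation action on the tiling space (\cite{D}), so this is a problem about dynamical spectrum.

For Bragg peaks the answer is arithmetic. In dimension one there are nonconstant eigenfunctions exactly when the expansion factor is a Pisot number (\cite{S1}), and Pisot families play the corresponding role in higher dimensions (\cite{LS2}). Whether the spectrum is then entirely discrete can be tested by looking for coincidences (\cite{S1}, \cite{BSW}). When the test fails, or the expansion is not Pisot, it remains to say what kind of continuous spectrum is present.

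In this article we show that diffuse spectrum also obeys an arithmetic law. Call an expansion $\Lambda$ of $\R^n$ {\em hyperbolic} if no algebraic conjugate of an eigenvalue of $\Lambda$ has modulus one. Every Pisot family expansion is hyperbolic. Our main result (Theorem \ref{main}) is that
\begin{quote}
{\em if a substitution tiling system with hyperbolic expansion $\Lambda$ has an absolutely continuous spectral component, then $|\det\Lambda|$ lies in a cyclotomic field.}
\end{quote}
Beyond primitivity, aperiodicity and finite local complexity, nothing is assumed about the tiles or the rule. For instance, every substitution on the line whose expansion factor is a Pisot number with a non-real conjugate has purely singular spectrum. The theorem also applies to the subshift of a substitution on letters whose matrix has no eigenvalue of modulus one.

The classical source of absolutely continuous spectrum is the Rudin--Shapiro substitution (\cite{Q}). It and its generalizations (\cite{F}, \cite{CGS}) have constant length, and one might guess that `cyclotomic' could be replaced by `rational'. It cannot. Example \ref{silver} has the Pisot expansion factor $2+\sqrt2$ and a Lebesgue component. Theorem \ref{quadratic} gives weakly mixing examples in every real quadratic field. We know of no earlier one-dimensional example in which all powers of the expansion factor are irrational.

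The closest earlier results on singularity are of two kinds. For substitutions of constant length $q$, Berlinkov and Solomyak (\cite{BeS}) show that an absolutely continuous component requires an eigenvalue of modulus $\sqrt q$. For general substitutions, Baake, G\"ahler and Ma\~nibo (\cite{BGM}) and Bufetov and Solomyak (\cite{BuS}) obtain singularity from a strict upper bound on a Lyapunov exponent, which must then be verified for the substitution or family at hand (as in \cite{BFGR}). We use their matrix cocycle, but estimate no exponent. Instead we make a Hilbert space out of the relation of eventual coincidence used in \cite{BSW}. Its absolutely continuous part turns out to be cut out by characters of a finite group, and the cocycle there has a piece that preserves a sesquilinear form up to the factor $|\det\Lambda|$.

Section \ref{defs} collects the background. Section \ref{sufficient} introduces the Hilbert space and gives a criterion for singularity, Section \ref{necessary} proves the main theorem, and Section \ref{apps} contains the examples.

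\section{Definitions and background}\label{defs}

We follow the terminology of \cite{BSW}. The {\em prototiles} $\rho_1,\ldots,\rho_\ell$ are labeled compact subsets of $\R^n$, each the closure of its interior. A {\em substitution} $\Phi$ with linear expansion $\Lambda$ assigns to $\rho_j$ a patch
$$\Phi(\rho_j)=\{\rho_i+d:\ 1\le i\le\ell,\ d\in\mathcal D_{ij}\}$$
with support $\Lambda\spt(\rho_j)$. The elements of the finite sets $\mathcal D_{ij}$ are the {\em digits}, and $M=(\sharp\mathcal D_{ij})$ is the {\em transition matrix}. Substitutions are assumed to be primitive, aperiodic, and of translational finite local complexity (FLC). We write $\Omega_\Phi$ for the tiling space and put
$$\theta:=|\det\Lambda|.$$
We use the following standard facts.
\begin{itemize}
\item The $\R^n$-action on $\Omega_\Phi$ has a unique invariant probability measure $\mu$, and $\Phi$ is a homeomorphism of $\Omega_\Phi$ preserving $\mu$ (\cite{S1}, \cite{S2}).
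\item Boundaries of tiles have measure zero (\cite{P}). Hence $\theta$ is the Perron--Frobenius eigenvalue of $M$, and its other algebraic conjugates have modulus less than $\theta$.
\item The eigenvalues of $\Lambda$ are algebraic integers (\cite{LS1}).
\end{itemize}
A primitive aperiodic substitution $\phi$ on $\ell$ letters determines such a $\Phi$ with $n=1$, and also a uniquely ergodic subshift $X_\phi$. An action has {\em singular spectrum} if the spectral measure of every $L^2$ function is singular with respect to Lebesgue measure; atoms are allowed. We denote by $\Qab$ the union of all cyclotomic fields.

To treat tiling spaces and subshifts together, we record the positions of tiles in an abstract lattice. A {\em lift} of $\Phi$ consists of a free abelian group $L_0$ of finite rank, an injective endomorphism $A$ of $L_0$ with no eigenvalue of modulus one, a homomorphism $\iota:L_0\to\R^n$ with $\iota A=\Lambda\iota$, and sets $D_{ij}\subset L_0$ that $\iota$ maps bijectively onto the $\mathcal D_{ij}$, subject to condition (F) below. Put $L:=\bigcup_{N\ge0}A^{-N}L_0\subset L_0\otimes\Q$ and extend $\iota$ to $L$. The image of $\iota$ spans $\R^n$. A {\em lifted tile} is a pair $e=(i,x)$ with {\em type} $i$ and {\em position} $x\in L$. Its support is $\spt(\rho_i)+\iota x$. The {\em offset} of $(i,x)$ and $(i',x')$ is $x-x'$. Lifted tiles are substituted by
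$$\sigma(j,x):=\{(i,Ax+d):\ 1\le i\le\ell,\ d\in D_{ij}\}.$$
Call a subset of $L$ {\em $\iota$-bounded} if its image under $\iota$ is bounded, and {\em locally finite} if it meets each $\iota$-bounded set in a finite set. The condition is:
\begin{itemize}
\item[(F)] The offsets of pairs of tiles lying in a common $\sigma^N(e)$, for all $N$ and $e$, form a locally finite set.
\end{itemize}

There are two lifts that we need. If $\Lambda$ is hyperbolic, the {\em geometric lift} has for $L_0$ the $\Z[\Lambda]$-module generated by the digits, with $A=\Lambda$ and $\iota$ the inclusion. This group is finitely generated because $\Lambda$ satisfies a monic integer polynomial, and (F) is FLC.

Next let $\phi$ be a substitution on letters such that $M$ has no eigenvalue of modulus one, and no ratio of distinct nonzero eigenvalues of $M$ is a root of unity. For $m\in\Z^\ell$ let $s_j(m)$ be the sum of the entries of $M^jm$. By the Skolem--Mahler--Lech theorem, either $s_j(m)=0$ for all $j\ge\ell$, or $s_j(m)\ne0$ for all large $j$. The {\em symbolic lift} has for $L_0$ the quotient of $\Z^\ell$ by the vectors of the first kind. The map $A$ is induced by $M$, and $\iota m:=\lim\theta^{-j}s_j(m)$; the values of $\iota$ on the standard basis are the tile lengths. The set $D_{ij}$ consists of the classes of the abelianized prefixes of $\phi(j)$ that are followed by $i$. Offsets within $\sigma^N(e)$ are, up to sign, abelianized subwords, so (F) holds.

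Fix a lift. Let $\T$ be the compact dual of the discrete group $L$, with Haar measure $dk$. The {\em Fourier matrices} (\cite{BGM}, \cite{BuS}) are
$$B(k)_{ij}:=\sum_{d\in D_{ij}}k(d),\qquad B_N(k):=B(k)B(kA)\cdots B(kA^{N-1}),$$
where $kA$ means $k\circ A$. They depend only on the restriction of the character $k$ to $L_0$, and $B_N(k)_{ij}$ is the sum of $k(x)$ over $(i,x)\in\sigma^N(j,0)$.

We recall how these matrices control the spectrum. For $T\in\Omega_\Phi$, consider the Dirac comb on the points $\Lambda^jx$ with $\rho_i+x\in\Phi^{-j}(T)$. Integrating test functions against these combs, for all $i$ and $j$, gives functions with dense span in $L^2(\mu)$, since almost every tiling is the union of its supertiles at the origin. Their spectral measures are obtained by multiplying the diffraction measures of the combs by continuous functions (\cite{D}). For fixed $j$, the diffraction and cross-diffraction measures form a translation bounded, positive semidefinite $\ell\times\ell$ matrix of measures on $\R^n$. Let $h_j(\omega)$ be the density of its absolutely continuous part. Then the spectrum is singular if all $h_j$ vanish. By scaling, $h_j(\omega)=\theta^{-j}h_0((\Lambda^*)^j\omega)$. Each comb of order $j$ is a finite sum of translates of combs of order $j+N$, so
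\begin{equation}\label{renorm}
h_j(\omega)=B_N(k_j)\,h_{j+N}(\omega)\,B_N(k_j)^*\qquad\text{for a.e. }\omega,
\end{equation}
where $k_j(m)=\exp(-2\pi i\langle\omega,\Lambda^jm\rangle)$ and the lift is the geometric one.

For $X_\phi$ we use the indicator functions of the sets $\phi^j[i]$, $j\ge\ell$, whose translates have dense span (\cite{Q}). Let $h_j(\omega)$, $\omega\in[0,1)$, be the absolutely continuous density of their matrix of spectral measures. Then \eqref{renorm} holds for the symbolic lift with $k_j(m)=\exp(-2\pi i\omega s_j(m))$, and $\int\|h_j\|=O(\theta^{-j})$.

Finally, some algebra. Let $R$ be the ring of finitely supported functions $L\to\C$ under convolution, with basis $\{\delta_m\}_{m\in L}$. It is a domain, and we denote its fraction field by $\F$. Convolution is written as a product. For $g:L\to\C$ put
$$(\sigma g)(m):=g(A^{-1}m),\qquad \bar g(m):=\overline{g(-m)}.$$
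These operations give commuting automorphisms of $R$ and $\F$. We also view $g\in R$ as the function $k\mapsto\sum g(m)k(m)$ on $\T$. A nonzero $g\in\F$ is then defined and nonzero almost everywhere, and its logarithmic Mahler measure $\mathfrak m(g):=\int\log|g|\,dk$ is finite. We have
$$\mathfrak m(gg')=\mathfrak m(g)+\mathfrak m(g'),\qquad \mathfrak m(\sigma g)=\mathfrak m(\bar g)=\mathfrak m(g).$$
Since $A$ has no nonzero periodic point, $k\mapsto kA$ is ergodic. So the fixed field of $\sigma$ in $\F$ is $\C$.

A {\em difference module} is a finite-dimensional $\F$-vector space with an additive bijection $\sigma$ satisfying $\sigma(gv)=\sigma(g)\sigma(v)$. Because the fixed field is algebraically closed, the tensor category generated by finitely many difference modules is the category of representations of a complex linear algebraic group (\cite{PS}, \S1.4). Chevalley's theorem on tensor products of representations in characteristic zero (\cite{C}) therefore gives:

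\begin{theorem}\label{chevalley}
The tensor product of two simple difference modules is semisimple.
\end{theorem}

\section{A sufficient condition for singular spectrum}\label{sufficient}

Fix a lift. Call $t\in\R^n$ {\em generic} if no $\Lambda^Nt$, $N\in\Z$, lies on the boundary of a lifted tile. Almost every $t$ is generic, and only such $t$ will be considered. For $t\in\spt(e)$ let $e_N(t)$ be the tile of $\sigma^N(e)$ whose support contains $\Lambda^Nt$. Lifted tiles $e,e'$ containing $t$ are {\em eventually coincident} at $t$ if $e_N(t)=e'_N(t)$ for some, and hence all larger, $N$. Let $Y_t$ be the countable set of classes $[e]$ of this equivalence relation, and let
$$Y:=\{(t,[e]):\ t\text{ generic},\ [e]\in Y_t\}.$$
We enumerate the lifted tiles and represent each class by its first member, which makes $Y$ a Borel space. Give it Lebesgue measure in $t$ and counting measure on each $Y_t$, and put $H:=L^2(Y)$.

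The group $L$ acts on $Y$ by translation, giving a unitary representation $U$ of $L$ on $H$. Substitution acts by $(t,[e])\mapsto(\Lambda t,[e_1(t)])$. This map is one-to-one by the definition of the classes. It is onto because $AL=L$, so that every lifted tile lies in some $\sigma(e)$. It multiplies measure by $\theta$. Let $\Sigma$ be composition with its inverse. Then $\theta^{-1/2}\Sigma$ is unitary and $\Sigma U_m=U_{Am}\Sigma$.

Let $\mathcal C\cong R^\ell$ be the module of finite complex linear combinations of lifted tiles, and let $\sigma$ act on $\mathcal C$ by sending $e$ to the sum of the tiles in $\sigma(e)$. Let $\xi e\in H$ be the indicator function of $\{(t,[e]):t\in\spt(e)\}$, and extend $\xi$ linearly. Then
$$\xi(\delta_mu)=U_m\xi u,\qquad \xi(\sigma u)=\Sigma\xi u\qquad(u\in\mathcal C).$$

Each vector in $H$ has a spectral measure on $\T$ with respect to $U$. Let $P$ be the orthogonal projection onto the space of vectors whose spectral measures are absolutely continuous with respect to $dk$.

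\begin{theorem}\label{criterion}
Suppose that $P\xi=0$. If the lift is geometric, the $\R^n$-action on $\Omega_\Phi$ has singular spectrum. If it is symbolic, $X_\phi$ has singular spectrum.
\end{theorem}
\begin{proof}
Put $\beta_N(k):=\theta^{-N/2}\|B_N(k)\|$, using the operator norm. We first show that
\begin{equation}\label{L1}
\int_\T\beta_N\,dk\to0.
\end{equation}
(Conditions of this form are familiar from the theory of Riesz products; see \cite{B}.) Let $e=(j,0)$ and
$$w_N(k):=\theta^{-N}\sum_i\vol(\rho_i)\,|B_N(kA^{-N})_{ij}|^2.$$
For $m\in L$ and $e'=(j,m)$, the integral $\int k(m)w_N(k)\,dk$ is $\theta^{-N}$ times the total volume of the tiles common to $\sigma^N(e)$ and $\sigma^N(e')$. This is the measure of $\{t:e_N(t)=e'_N(t)\}$, which increases to $\langle U_m\xi e,\xi e\rangle$. So $w_N\,dk$ converges weakly to the spectral measure $\nu$ of $\xi e$, which is singular. Given $\epsilon>0$, choose an open set $O$ of Haar measure less than $\epsilon$ with $\nu(\T\setminus O)<\epsilon$. The Cauchy--Schwarz inequality on $O$ and on its complement gives
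$$\limsup_N\int\sqrt{w_N}\,dk\le\sqrt{\epsilon\vol(\rho_j)}+\sqrt\epsilon.$$
This holds for each $j$, and \eqref{L1} follows.

Now let $\omega$ be a uniformly distributed random point of a ball about the origin in the geometric case, and of $[0,1)$ in the symbolic case. Put $X_j:=\theta^j\|h_j(\omega)\|$. By \eqref{renorm},
\begin{equation}\label{ineq}
X_j\le\beta_N(k_j)^2X_{j+N}.
\end{equation}
We make three observations.
\begin{enumerate}
\item $\mathbb E X_j\le K$ for some constant $K$. In the geometric case this follows from scaling and translation boundedness.
\item For fixed $j$, $\mathbb E\,\beta_N(k_j)^2$ is bounded in $N$. Indeed, each entry of $B_N(k_j)$ is an exponential sum in $\omega$ with $O(\theta^N)$ uniformly separated frequencies.
\item As $j\to\infty$, the distribution of $k_j$ tends to Haar measure on the dual of $L_0$. Indeed, $\mathbb E\,k_j(m)\to0$ for $m\ne0$, because $|\Lambda^jm|\to\infty$ in the first case and $s_j(m)$ is eventually nonzero in the second.
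\end{enumerate}
By \eqref{ineq}, $X_j>\epsilon$ implies $\beta_N(k_j)>\epsilon$ or $X_{j+N}>1/\epsilon$. So (1) and (3) give
$$\limsup_j\,\mathbb P(X_j>\epsilon)\le\epsilon^{-1}\int\beta_N\,dk+K\epsilon$$
for all $N$ and $\epsilon$. By \eqref{L1}, $X_j\to0$ in probability. Now fix $j$ and let $N\to\infty$ in \eqref{ineq}. By (2), the right side tends to zero in probability. Thus $h_j=0$ almost everywhere.
\end{proof}

\section{A necessary condition for absolutely continuous spectrum}\label{necessary}

\begin{theorem}\label{main}
Suppose that either
\begin{enumerate}
\item[(a)] $\Phi$ is a substitution in $\R^n$ with hyperbolic expansion, and the spectrum of the $\R^n$-action on $\Omega_\Phi$ is not singular; or
\item[(b)] $\phi$ is a substitution on letters whose matrix has no eigenvalue of modulus one, and the spectrum of $X_\phi$ is not singular.
\end{enumerate}
Then the Perron--Frobenius eigenvalue $\theta$ lies in a cyclotomic field.
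\end{theorem}

The proof occupies this section. Fix a lift, and for $u,v\in\mathcal C$ define a function $G(u,v):L\to\C$ by
$$G(u,v)(m):=\langle P\xi u,U_m\xi v\rangle.$$

\begin{lem}\label{P}
The projection $P$ commutes with $\Sigma$, with multiplication by bounded functions of $t$, and with every bounded operator that commutes with $U$. Each $G(u,v)$ has $\iota$-bounded support and tends to zero at infinity in the discrete group $L$. For $g,g'\in R$,
\begin{equation}\label{G}
G(gu,g'v)=g\bar g'\,G(u,v),\qquad G(\sigma u,\sigma v)=\theta\,\sigma G(u,v).
\end{equation}
\end{lem}
\begin{proof}
An operator commuting with $U$ preserves $PH$, and so does its adjoint. The operators $\Sigma^{\pm1}$ move spectral measures, up to a constant factor, by automorphisms of $\T$. Multiplication by $e^{2\pi i\langle\omega,t\rangle}$ moves them by a translation of $\T$. All of these operators therefore commute with $P$, and the exponentials generate $L^\infty(\R^n)$. It follows that $P\xi u$ vanishes for $t$ outside the supports of the tiles of $u$, so $G(u,v)$ has $\iota$-bounded support. Its decay is the Riemann--Lebesgue lemma. The identities \eqref{G} follow from the commutation relations.
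\end{proof}

Since $P$ commutes with $L^\infty(\R^n)$, it is given by a measurable family of projections $P_t$ of $\ell^2(Y_t)$. Let $p_t(e,e')$ be the matrix entries of $P_t$, so that
$$\langle P\xi e,\xi e'\rangle=\int_{\spt(e)\cap\spt(e')}p_t(e,e')\,dt.$$
Almost everywhere, these entries are invariant under $L$ and under substitution.

Let $e,e'$ contain $t$ and let $z_N$ be the offset of $e_N(t)$ and $e'_N(t)$. Then $z_{N+1}-Az_N$ lies in a fixed finite subset of $L_0$, and $z_N\in L_0$ for large $N$. Choose adapted norms on the stable and unstable subspaces of $A$ in $L_0\otimes\R$. There is a constant $K$, independent of $e,e',t$, such that the stable component of $z_N$ eventually has norm at most $K$, and the unstable component tends to infinity if its norm ever exceeds $K$. So there is a fixed finite set $Z\subset L_0$ such that
\begin{equation}\label{dichotomy}
\text{either } z_N\in Z\text{ for all large }N,\quad\text{or } z_N\text{ leaves every finite set.}
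\end{equation}
In the first case we say that $e$ and $e'$ {\em shadow} each other at $t$. (This is a form of the global shadowing used in \cite{BG}.) Shadowing induces an equivalence relation on $Y_t$, invariant under $L$ and substitution, whose classes we call {\em blocks}. A block has at most $\ell\cdot\sharp Z$ elements.

\begin{lem}\label{blocks}
For almost every $t$, $p_t(e,e')=0$ unless $e$ and $e'$ shadow each other at $t$.
\end{lem}
\begin{proof}
Fix $e,e'$, write $p(t)=p_t(e,e')$, and let $E\subset\spt(e)\cap\spt(e')$ be the set where they do not shadow. The cells
$$\Lambda^{-N}\big(\spt(f)\cap\spt(f')\big),\qquad f\in\sigma^N(e),\ f'\in\sigma^N(e'),$$
form a refining sequence of partitions of $\spt(e)\cap\spt(e')$ with mesh tending to zero. There are at most $K\theta^N$ nonempty cells at stage $N$, for some $K$. The conditional expectations $p_N$ of $p$ on these partitions converge to $p$ in $L^1$. The integral of $p$ over the displayed cell is $\theta^{-N}\langle P\xi f,\xi f'\rangle$.

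Given $\epsilon>0$, Lemma \ref{P} provides a finite set $W\subset L$ such that $|\langle P\xi f,\xi f'\rangle|<\epsilon$ when the offset of $f,f'$ is not in $W$. Let $E_N$ be the union of the cells with offset not in $W$. Then $\int_{E_N}|p_N|\le K\epsilon$. By \eqref{dichotomy}, $\vol(E\setminus E_N)\to0$. Hence $\int_E|p|\le K\epsilon$.
\end{proof}

\begin{pro}\label{cyclotomic}
For almost every $t$, the entries of $P_t$ lie in $\Qab$.
\end{pro}
\begin{proof}
First, $L$ and substitution together act ergodically on $Y$. Indeed, the proportion that an invariant set occupies in $\{(t,[e]):t\in\spt(e)\}$ depends only on the type of $e$. It is unchanged when this set is pulled back by a power of the substitution. By martingale convergence, one of these $\ell$ proportions is $0$ or $1$. By primitivity, each of them is an average of all of them with positive weights. So all are $0$ or all are $1$.

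To a point of $Y$ attach the restriction of $P_t$ to its block, regarded as a matrix up to renumbering. This is an invariant measurable function, so it is almost everywhere equal to a single $r\times r$ matrix $\Pi$. By Lemma \ref{blocks}, $\Pi$ is a projection. Let $\Gamma$ be the group of permutation matrices that commute with $\Pi$.

Let $O$ be an orbit of $\Gamma$ on $\{1,\ldots,r\}^2$. Any two identifications of a block with $\{1,\ldots,r\}$ that carry $P_t$ to $\Pi$ differ by an element of $\Gamma$. So the $0$-$1$ matrix of $O$ is well defined on almost every block, and defines a bounded operator on $H$. This operator commutes with $U$, and hence with $P$. The matrices of the orbits span the commutant of $\Gamma$. Therefore $\Pi$ is a central idempotent of that commutant. That is, $\Pi$ is a sum of isotypic projections
$$\frac{\chi(1)}{\sharp\Gamma}\sum_{\gamma\in\Gamma}\overline{\chi(\gamma)}\,\gamma,$$
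with $\chi$ ranging over some irreducible characters of $\Gamma$. Character values are sums of roots of unity.
\end{proof}

The next lemma turns an infinite linear relation into a finite one. Its proof is a count in the spirit of Tamari's proof of the Ore condition for group rings of amenable groups (\cite{T}).

\begin{lem}\label{count}
Let $g_1,\ldots,g_s:L\to\C$ have $\iota$-bounded supports and let $a_1,\ldots,a_s:L\to\C$ have locally finite supports. If $\sum a_ig_i$ is a nonzero element of $R$, then there are $p_i\in R$ for which $\sum p_ig_i$ is a nonzero element of $R$.
\end{lem}
\begin{proof}
Put $q:=\sum a_ig_i$; each value of each convolution is a finite sum. Choose a subgroup $L'\subset L$ that $\iota$ maps isomorphically onto a lattice in $\R^n$, and coordinates in which this lattice is $\Z^n$. For a positive integer $r$ let $Q_r:=\iota^{-1}([-r,r)^n)$. Every coset of $L'$ meets $Q_r$ in $(2r)^n$ points. Take an integer $K$ such that $\iota$ maps the supports of $q$ and of the $g_i$ into $(-K,K)^n$. Fix $r$ so large that
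$$2s\big((2r+4K)^n-(2r)^n\big)<(2r)^n.$$
Let $W$ be the finite set of points of $Q_{2r+2K}$ at which some $a_i$ is nonzero. Since $L/L'$ is abelian, it has a finite nonempty subset $E$ with $\sharp(E+W)\le2\,\sharp E$.

Consider the $c\in R$ supported on the points of $Q_r$ that lie over $E$. They form a space of dimension $(2r)^n\sharp E$. Within $Q_{r+2K}$, each $ca_i$ is supported on points lying over $E+W$. By the choice of $r$, there is such a $c\ne0$ for which every $ca_i$ vanishes on $Q_{r+2K}\setminus Q_r$. Let $p_i\in R$ be the restriction of $ca_i$ to $Q_r$. Then $\sum p_ig_i$ agrees with $\sum(ca_i)g_i=cq$ on $Q_{r+K}$, and both functions vanish outside $Q_{r+K}$. So $\sum p_ig_i=cq\ne0$.
\end{proof}

The functions $a_i$ will come from correlations between supertiles. For lifted tiles $e,e'$ let $\eta_N(z)$ be $\theta^{-N}$ times the number of pairs in $\sigma^N(e)\times\sigma^N(e')$ with offset $z$.

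\begin{lem}\label{eta}
The sum of $\eta_N$ over any $\iota$-bounded set is bounded in $N$. The set of $z$ with $\limsup_N\eta_N(z)>0$ is locally finite.
\end{lem}
\begin{proof}
There are $O(\theta^N)$ tiles in $\sigma^N(e)$, and each has boundedly many tiles of $\sigma^N(e')$ within a given distance. This proves the first statement.

Suppose that $|\iota z|\le r$ and $\limsup\eta_N(z)>0$. Let $E_N$ be the union of the sets $\Lambda^{-N}\spt(f)$ over the pairs $(f,f')$ counted by $\eta_N(z)$. Then $\limsup\vol(E_N)>0$, so some generic $t\in\spt(e)$ lies in infinitely many $E_N$. The distance from the points of $E_N$ to $\spt(e')$ tends to zero, so $t\in\spt(e')$ also.

When $t\in E_N$, there is $f'\in\sigma^N(e')$ such that $(e_N(t),f')$ has offset $z$. The tiles $f'$ and $e'_N(t)$ lie in one supertile, at a distance bounded in terms of $r$. By (F), their offset lies in a finite set $W_r$ depending only on $r$. Thus $z_N\in z+W_r$ for infinitely many $N$. By \eqref{dichotomy}, $z\in Z-W_r$.
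\end{proof}

Let $\mathcal N\subset\mathcal C$ be the kernel of $P\xi$. It is a submodule, and $u\in\mathcal N$ if and only if $\sigma u\in\mathcal N$. A nonzero element of $R$ is nonzero almost everywhere on $\T$, so it acts injectively on $PH$. Hence $\mathcal C/\mathcal N$ is torsion free, and embeds in
$$V:=\F\otimes_R(\mathcal C/\mathcal N).$$
The map $\sigma$ is injective on $V$, and therefore bijective. So $V$ is a difference module.

\begin{pro}\label{dual}
Let $S$ be a simple submodule of $V$, of dimension $s$, and let $\Delta\in\F^\times$ be the determinant of the matrix of $\sigma$ in some basis of $S$. Then
\begin{equation}\label{det}
\Delta\bar\Delta=\theta^s\,\sigma(x)/x\qquad\text{for some }x\in\F^\times.
\end{equation}
In particular, $\mathfrak m(\Delta)=\frac s2\log\theta$.
\end{pro}
\begin{proof}
Choose $b_1,\ldots,b_s\in\mathcal C$ whose images form a basis of $S$. Extend the coordinate functions linearly to $V$ and clear denominators. This gives a nonzero $q\in R$ and $R$-linear maps $c_i:\mathcal C\to R$ such that $qu\equiv\sum c_i(u)b_i$ modulo $\mathcal N$ whenever the image of $u$ lies in $S$. Apply this to $u_N:=\sigma^Nb_1$. By \eqref{G},
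\begin{equation}\label{relation}
q\bar q\;\sigma^NG(b_1,b_1)=\sum_{i,j}a_{ij}^N\,G(b_i,b_j),\qquad a_{ij}^N:=\theta^{-N}c_i(u_N)\overline{c_j(u_N)}.
\end{equation}

We let $N\to\infty$. For $m\ne0$ the points $A^{-N}m$ are distinct, and $G(b_1,b_1)$ vanishes at infinity. So the left side of \eqref{relation} converges pointwise to $\|P\xi b_1\|^2q\bar q$, a nonzero element of $R$. Each $|a_{ij}^N|$ is bounded by a fixed finite linear combination of translates of the functions $\eta_N$ for pairs of tiles occurring in $b_1$. By Lemma \ref{eta}, along a subsequence the $a_{ij}^N$ converge pointwise to functions $a_{ij}$ with locally finite support. Moreover, their $\ell^1$ norms on each $\iota$-bounded set are bounded. Since $G(b_i,b_j)$ has $\iota$-bounded support and vanishes at infinity, the convolutions converge as well:
$$\sum_{i,j}a_{ij}\,G(b_i,b_j)=\|P\xi b_1\|^2q\bar q.$$
By Lemma \ref{count}, the $R$-module generated by the $G(b_i,b_j)$ contains a nonzero element of $R$.

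Let $\bar S$ be $S$ with its scalar multiplication twisted by $g\mapsto\bar g$. It is again a simple difference module. By \eqref{G}, $G$ induces an $\F$-linear map
$$S\otimes_\F\bar S\longrightarrow\F\otimes_R\C^L$$
that intertwines $\sigma\otimes\sigma$ with $\theta\sigma$. We have just shown that its image contains the line $\F\delta_0$. Thus the difference module $(\F,\theta\sigma)$ is a subquotient of $S\otimes\bar S$. By Theorem \ref{chevalley}, it is a quotient. In other words, there is a nonzero sesquilinear form $X:S\times S\to\F$ with
$$X(\sigma u,\sigma v)=\theta\,\sigma X(u,v).$$
The left kernel of $X$ is a proper submodule of $S$, so $X$ is nondegenerate. Taking determinants in the given basis yields \eqref{det} with $x=\det X$. The last statement follows by applying $\mathfrak m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\tau$ be an automorphism of $\C$ that fixes $\Qab$ pointwise. It suffices to show that $|\tau\theta|=\theta$. For then $\tau\theta=\theta$ by the Perron--Frobenius theorem, and as $\tau$ is arbitrary, $\theta\in\Qab$. In case (b) we may therefore replace $\phi$ by a power, which does not change $X_\phi$, so that the symbolic lift is defined. In case (a) we use the geometric lift.

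By Theorem \ref{criterion}, $P\xi\ne0$. So $V\ne0$, and $V$ has a simple submodule $S$. Let $s$ and $\Delta$ be as in Proposition \ref{dual}.

Let $\tau$ act on $R$, $\F$ and $\mathcal C$ through the coefficients. This action commutes with $\sigma$. An element $u\in\mathcal C$ lies in $\mathcal N$ exactly when, for almost every $t$, the matrix $P_t$ annihilates the finitely supported vector $\xi u|_{Y_t}$. By Proposition \ref{cyclotomic}, this condition is preserved by $\tau$. So $\tau$ acts on $V$, and $\tau S$ is a simple submodule of $V$ with dimension $s$ and determinant $\tau\Delta$. Proposition \ref{dual}, applied to $\tau S$, gives
$$\mathfrak m(\tau\Delta)=\tfrac s2\log\theta.$$
The automorphism $\tau':y\mapsto\overline{\tau(\bar y)}$ of $\C$ also fixes $\Qab$, and $\tau(\bar\Delta)=\overline{\tau'\Delta}$. Hence $\mathfrak m(\tau(\bar\Delta))=\frac s2\log\theta$ too. Now apply $\tau$ to \eqref{det}, and then apply $\mathfrak m$. The result is $s\log\theta=s\log|\tau\theta|$.
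\end{proof}

\begin{cor}\label{pisot}
Let $\lambda$ be a Pisot number such that $\Q(\lambda)$ is not an abelian extension of $\Q$. This is the case, for example, if $\lambda$ has a non-real conjugate. Then every substitution in $\R^n$ with expansion $\lambda I$ has singular dynamical spectrum and singular diffraction.
\end{cor}
\begin{proof}
The expansion is hyperbolic and $\theta=\lambda^n$. No other conjugate of $\lambda$ has the same $n$-th power, so $\Q(\theta)=\Q(\lambda)$.
\end{proof}

\section{Applications}\label{apps}

\begin{ex}({\bf Cubic expansions})
The real roots of $x^3-x^2-x-1$ and $x^3-x-1$ are Pisot numbers with non-real conjugates. So every tiling substitution whose expansion factor is a power of one of them has singular spectrum, however many prototiles it has. In particular, no primitive recoloring of the Rauzy substitution $1\mapsto12$, $2\mapsto13$, $3\mapsto1$ gives a tiling with diffuse diffraction.

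For a non-Pisot example, take $1\mapsto2$, $2\mapsto3$, $3\mapsto1112$. Its characteristic polynomial $x^3-x-3$ is irreducible and has two non-real roots of modulus greater than one. By Theorem \ref{main}, its tiling space and its subshift both have singular spectrum. The same is true of every substitution whose matrix is a power of this one.
\end{ex}

We turn to substitutions that do have a Lebesgue component. Let the prototiles be intervals $[0,l_i]$, $i=1,\ldots,\ell$, whose lengths take two rationally independent values, and let $L_0$ be the group generated by these values. A {\em weighted patch} is a finite set of non-overlapping tiles with positions in $L_0$, each carrying a root of unity. We regard it as an element $u=(u_1,\ldots,u_\ell)$ of $\C[L_0]^\ell$, and write $|u|$ for the total length of its tiles. Put
$$[u,v]:=\sum_il_i\,u_i\bar v_i\in\C[L_0].$$
A family of weighted patches is {\em orthogonal} if $[u,u]=|u|\delta_0$ for each member and $[u,v]=0$ for distinct members. This property is unaffected by translating the members separately by elements of $L_0$. The following is the usual Rudin--Shapiro argument (compare \cite{F}), with lengths as weights.

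\begin{lem}\label{unitary}
Let $\lambda>1$, and suppose that $u^1,\ldots,u^\ell$ is an orthogonal family in which $u^j$ has support $[0,\lambda l_j]$. Then there is a primitive aperiodic substitution, with expansion factor a power of $\lambda$, whose tiling space and subshift each carry a function with spectral measure equivalent to Lebesgue measure.
\end{lem}
\begin{proof}
Take as letters the pairs $(j,\zeta)$, with $\zeta$ in the finite group generated by the weights. Replace $(j,\zeta)$ by the word read from $\zeta u^j$. Some power of this substitution is primitive on some invariant set of letters. We restrict to that set, let $J$ be the set of indices $j$ occurring in it, and let $N$ run through the multiples of that power.

For a character $k$ of $L_0$, let $E(k)_{ij}$ be the value of $u^j_i$ at $k$, and let $W=\operatorname{diag}(l_i)$. Orthogonality says that $E(k)^*WE(k)=\lambda W$. So the product $E_N(k):=E(k)E(k\lambda)\cdots E(k\lambda^{N-1})$ satisfies $E_N^*WE_N=\lambda^NW$. The columns of $E_N$ indexed by $J$ vanish outside $J$, so the same identity holds for the $J\times J$ submatrices. These are square, and so their rows satisfy
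$$\sum_{j\in J}\frac{|E_N(k)_{ij}|^2}{\lambda^Nl_j}=\frac1{l_i}\qquad(i\in J).$$

Fix $i\in J$ and take $k(x)=e^{-2\pi i\omega x}$. Then $E_N(k)_{ij}$ is the Fourier transform of the comb that gives weight $\zeta$ to each tile $(i,\zeta)$ in a supertile of length $\lambda^Nl_j$. By unique ergodicity, each summand, multiplied by $d\omega$, converges vaguely to the diffraction measure of this comb on a whole tiling. That measure is therefore $d\omega/(l_i\,\sharp J)$. Smoothing the comb by a test function gives the required function on the tiling space.

For the subshift, take for $k$ the character with value $e^{-2\pi i\omega}$ on both tile lengths. Each summand then converges to a positive multiple of the spectral measure of the function that is $\zeta$ on the cylinder of $(i,\zeta)$, for each $\zeta$, and zero elsewhere. Finally, a system with continuous spectrum is not periodic.
\end{proof}

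\begin{ex}\label{silver}({\bf A Pisot substitution with a Lebesgue component})
Take four tiles $a,b,c,d$ of lengths $\sqrt2,1,1,\sqrt2$ and lay them end to end in this order. With $\zeta=e^{\pi i/4}$, form four weighted patches from the columns of
$$\begin{pmatrix}
-1&1&0&-1\\
\zeta&1&1&\zeta^{-1}\\
\zeta^{-1}&1&-1&\zeta\\
-i&0&1&i
\end{pmatrix},$$
where a zero means that the tile is omitted. Since $\zeta+\zeta^{-1}=\sqrt2$ and $\zeta-\zeta^{-1}=i\sqrt2$, the columns are orthogonal for the weights $\sqrt2,1,1,\sqrt2$. The supports of the patches are intervals, with lengths $2+\sqrt2$ times those of $a,b,c,d$. The substitution of Lemma \ref{unitary} is, with $k\in\Z/8\Z$,
\begin{align*}
a_k&\mapsto a_{k+4}\,b_{k+1}\,c_{k-1}\,d_{k-2}, & b_k&\mapsto a_k\,b_k\,c_k,\\
d_k&\mapsto a_{k+4}\,b_{k-1}\,c_{k+1}\,d_{k+2}, & c_k&\mapsto b_k\,c_{k+4}\,d_k.
\end{align*}
Its graph is strongly connected and has a loop at $b_0$, so it is already primitive. Its expansion factor is the Pisot number $2+\sqrt2$. The comb with weight $\zeta^k$ on each tile $a_k$ has diffraction measure $d\omega/(4\sqrt2)$.
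\end{ex}

\begin{ex}({\bf Real quadratic fields})
In Example \ref{silver}, orthogonality depends on writing $\sqrt2$ as a sum of roots of unity. Gauss sums do the same for every square root.
\end{ex}

\begin{theorem}\label{quadratic}
Every real quadratic field is generated by the expansion factor of a one-dimensional substitution whose tiling flow is weakly mixing and has a Lebesgue component. The associated subshift also has a Lebesgue component.
\end{theorem}
\begin{proof}
By Pell's equation, the field is $\Q(\sqrt{q(q-1)})$ for some $q\ge2$: if $x^2-Dy^2=1$ with $y\ne0$, take $q=x^2$. Put $\alpha:=q+\sqrt{q(q-1)}$.

For $m\ge1$ let $K_m$ be the $m\times m$ matrix with $(j,k)$ entry $\exp(\pi i(2jk+k^2+mk)/m)$. Then $K_m^*K_m=mI$. Completing the square and using the Gauss sum
$$\sum_{k=1}^me^{\pi i(k^2+mk)/m}=\sqrt m\,e^{\pi i(1-m)/4},$$
we see that the entries of $K'_m:=K_m^2/\sqrt m$ are roots of unity. Also $(K'_m)^*K'_m=mI$ and $K_m^*K'_m=\sqrt m\,K_m$.

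For $1\le i\le q$ and $1\le j\le q-1$, take a prototile $b_{ij}$ of length $\sqrt q$ and a prototile $c_{ij}$ of length $\sqrt{q-1}$. Form the words $\mathbf b_i=b_{i1}\cdots b_{i,q-1}$ and $\mathbf c_j=c_{1j}\cdots c_{qj}$, and lay out all the tiles in the order
$$\mathbf b_1\mathbf c_1\mathbf b_2\mathbf c_2\cdots\mathbf c_{q-1}\mathbf b_q.$$
The lengths of $\mathbf b_i$ and $\mathbf c_j$ add up to $\kappa:=\alpha\sqrt{q-1}$, and the whole word has length $(q-1)\alpha\sqrt q$. Form weighted patches from the columns of
$$\begin{pmatrix}
I_q\otimes K_{q-1}&K_q\otimes K'_{q-1}\\
K_q\otimes I_{q-1}&-K'_q\otimes K_{q-1}
\end{pmatrix},$$
whose upper rows are indexed by the $b_{ij}$ and lower rows by the $c_{ij}$. Columns in the same half are orthogonal. The weighted inner products between the two halves form the matrix
$$\sqrt q\;K_q\otimes(K_{q-1}^*K'_{q-1})-\sqrt{q-1}\;(K_q^*K'_q)\otimes K_{q-1}=0.$$
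So the family is orthogonal. The patches in the right half occupy the whole word. The patch $(i,j)$ in the left half occupies only $\mathbf b_i$ and $\mathbf c_j$, and it may have a gap.

To close the gaps we use the following operation, which we call {\em splicing}. Suppose that members $v^1,\ldots,v^s$ of an orthogonal family have equal total length and have been translated so as not to overlap. Replace them by the $s$ patches $\sum_he^{2\pi ihk/s}v^h$, $k=1,\ldots,s$. The new family is again orthogonal.

Fix $j$. For $i\le j$, the patch $(i,j)$ consists of $\mathbf b_i$, a gap of length $(j-i)\kappa$, and $\mathbf c_j$. These $j$ patches have gaps $0,\kappa,\ldots,(j-1)\kappa$, so they can be nested to fill an interval of length $j\kappa$. For $i>j$, the patch $(i,j)$ consists of $\mathbf c_j$, a gap of length $(i-j-1)\kappa$, and $\mathbf b_i$. These $q-j$ patches can be nested in the same way. Splice each of these nests. Every member of the family is now supported on an interval. Half of them have lengths of the form $s\alpha\sqrt{q-1}$ and half have lengths of the form $s\alpha\sqrt q$, with $1\le s\le q-1$.

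Let $N\ge2$ be a multiple of $(q-1)!$. Take $N$ disjoint copies of the set of prototiles, with a copy of the family on each. For a member with multiplier $s$, divide its $N$ copies into $s$ groups of size $N/s$, lay each group end to end, and splice it. We obtain an orthogonal family of $2Nq(q-1)$ intervals, half of length $N\alpha\sqrt q$ and half of length $N\alpha\sqrt{q-1}$. These numbers match those of the prototiles, so Lemma \ref{unitary} applies with $\lambda=N\alpha$.

The conjugate $N(q-\sqrt{q(q-1)})$ of $\lambda$ lies strictly between $1$ and $\lambda$. So every power of $\lambda$ generates the given field, and none is a Pisot number. By \cite{S1}, the tiling flow is weakly mixing.
\end{proof}

\begin{rem}
For fields of degree at most two, Theorem \ref{quadratic} and the Rudin--Shapiro substitution show that Theorem \ref{main} cannot be improved by further restricting the field $\Q(\theta)$. We do not know whether every real abelian field occurs, or whether a Pisot unit such as the golden mean can itself be the expansion factor of a substitution with a Lebesgue component. Our proof also leaves open the case of conjugates on the unit circle, where \eqref{dichotomy} is not available.
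\end{rem}

\end{document}
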